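\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{kxthm}{Theorem (Koll\'ar--Xu)}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fX}{\mathfrak X}
\begin{document}

\title[Non-archimedean Calabi--Yau varieties]
{Fundamental groups of non-archimedean Calabi--Yau varieties}
\author{Claude}
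\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that the Berkovich space of a strict Calabi--Yau or hyperk\"ahler
variety over $\C_p$ is simply connected, in every dimension, for every~$p$, and
with no assumption on the reduction. More generally, the Berkovich space of a
smooth projective variety of characteristic zero has virtually abelian
fundamental group if the variety is birational to a klt variety with numerically
trivial canonical class, or if its anticanonical class is nef. These results are
deduced from a criterion valid in all characteristics: the fundamental group is
finite unless the cotangent bundle is pseudoeffective. They are then extended to
varieties of positive characteristic which lift to characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

In [KX], Koll\'ar and Xu examined the prediction of Kontsevich and Soibelman
(see [KS]) that the dual complex of a maximal degeneration of Calabi--Yau
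varieties is a sphere. Call a smooth projective variety of dimension $n\ge2$ a
\emph{strict Calabi--Yau variety} if it has trivial canonical bundle, no
nontrivial finite \'etale cover, and $h^i(\cO)=0$ for $0<i<n$. Their conclusions
include the following:

\begin{kxthm}
Let $Y$ be a minimal dlt degeneration, over the complex disk, of strict
Calabi--Yau varieties of dimension $n$. If the dual complex of the central fiber
has dimension $n$, then it is a simply connected rational homology sphere. For
$n\le3$ it is a sphere.
\end{kxthm}

By Nicaise and Xu [NX], this complex is a deformation retract of the Berkovich
space of the generic fiber over $\C((t))$. Hyperk\"ahler degenerations were
treated by Koll\'ar, Laza, Sacc\`a and Voisin [KLSV]. The Berkovich space is
defined over any non-archimedean field, whether or not good models exist, and
the problem arises of determining its topology when the residue characteristic
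is positive.

Over the disk, simple connectedness is the easy part of the theorem, because the
fundamental group of a nearby complex fiber maps onto that of the dual complex.
Over $\C_p$ there is no nearby complex fiber, and the resolution of
singularities on which the theory of skeleta rests is also missing (see [Ni]).
What survives is the fact that a \emph{finite} topological covering is an
algebraic \'etale cover. This shows that the fundamental group in question has
no nontrivial finite quotient, but it does not exclude an infinite group.

In this paper we settle the question of the fundamental group. Throughout, $K$
is an algebraically closed field, complete for a nontrivial non-archimedean
absolute value, and varieties are irreducible. For a smooth projective variety
$X$ over~$K$, the Berkovich space $X^\an$ is compact, Hausdorff, path connected
[B1], and locally contractible [B2]. We write $\pi_1(X^\an)$ for its ordinary
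topological fundamental group. Our main theorem reads as follows:

\begin{thm}\label{main}
Let $K$ have characteristic zero and arbitrary residue characteristic, and let
$X$ be a smooth projective variety of dimension $n$ over $K$. Assume that either
\begin{enumerate}
\item[(i)] $X$ is birational to a projective variety with klt singularities and
numerically trivial canonical class, or
\item[(ii)] $-K_X$ is nef.
\end{enumerate}
Then $\pi_1(X^\an)$ has an abelian subgroup of finite index generated by at most
$n$ elements. If $X$ has no nontrivial finite \'etale cover, then $X^\an$ is
simply connected.
\end{thm}

\begin{rems}
1. The bound $n$ is attained by totally degenerate abelian varieties.

\noindent 2. No hypothesis is made on the reduction of $X$. If $X$ does have a
strictly semistable model, then $X^\an$ retracts by deformation onto the dual
complex of the special fiber [B2], so the theorem applies to that complex.

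\noindent 3. In the situation of the last assertion, Andr\'e's tempered
fundamental group [A] of $X$ is trivial as well.
\end{rems}

In particular, we have a $p$-adic counterpart of the first assertion of the
theorem of Koll\'ar and Xu:

\begin{cor}\label{cy}
If $X$ is a strict Calabi--Yau or hyperk\"ahler variety over $\C_p$, then
$X^\an$ is simply connected. If $X$ is a strict Calabi--Yau variety of dimension
$n$ defined over a finite extension of $\Q_p$, then $X^\an$ has the rational
homotopy type of a point or of~$S^n$.
\end{cor}

Theorem \ref{main} rests on a general finiteness criterion. Fix an ample line
bundle $H$ on $X$. As in [HP], we say that $\Omega_X$ is \emph{not
pseudoeffective} if there is a constant $c>0$ such that
\[
H^0(X,S^i\Omega_X\otimes H^j)=0\qquad\text{whenever } j\ge1 \text{ and } i>cj .
\]
This does not depend on $H$, and it is unaffected by extension of the ground
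field.

\begin{thm}\label{finite}
Let $X$ be a smooth projective variety over $K$, in any characteristic. If
$\Omega_X$ is not pseudoeffective, then $\pi_1(X^\an)$ is finite.
\end{thm}

The proof bounds the degree of a covering of $(X\times X)^\an$ to which the
diagonal lifts. Such a covering carries at least as many independent sections of
a fixed line bundle as it has sheets, while the hypothesis on $\Omega_X$ leaves
room for only finitely many near the diagonal. This way of bounding a degree is
due to Napier and Ramachandran [NR], who used it over $\C$ to generalize Nori's
weak Lefschetz theorem [No]. The complex analog of Theorem~\ref{finite} follows
from their result, and we claim no novelty for it. The use of the diagonal to
study coverings goes back to Fulton and Hansen [FH]. Over $\C$ the sections come
from $L^2$ estimates. We obtain them instead by descending the covering to the
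Zariski topology of a model, where it is trivial on every irreducible subset.
Serre's vanishing theorem then holds uniformly for all coverings. To pass to
Theorem~\ref{main}, we use the structure theorems of H\"oring and Peternell
[HP], Gachet [G], Cao and H\"oring [CH], and Matsumura and Wang [MW].

These structure theorems are not available in positive characteristic. Our
second result gets around this when $X$ lifts. We call $X_0$ a \emph{lift} of
$X$ if there is a smooth projective morphism with geometrically connected fibers
onto an integral scheme $S$, flat and of finite type over $\Z$, such that $X$ is
the fiber over a point of $S(K)$ and $X_0$ is the generic fiber.

\begin{thm}\label{lift}
Let $K$ have characteristic $p>0$, and let $X$ be a smooth projective variety
over $K$ with a lift $X_0$. Then there is a complete algebraically closed
extension $K'$ of the function field of $S$, of mixed characteristic $(0,p)$,
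such that $\pi_1(X^\an)$ is a quotient of $\pi_1((X_0\otimes K')^\an)$.
\end{thm}

Thus $\pi_1(X^\an)$ is virtually abelian if $X_0$ geometrically satisfies (i) or
(ii), and it is trivial if $X_0$ is geometrically a strict Calabi--Yau or
hyperk\"ahler variety.

\begin{rem}
Our arguments say nothing about torsion in the higher homology of $X^\an$, nor
about Calabi--Yau varieties which do not lift. It would also be interesting to
know whether a variety over $\overline{\Q}$ whose complex points form a simply
connected space always has simply connected $p$-adic analytifications.
\end{rem}

In Sect.~1 we prove a weak Lefschetz theorem for Berkovich spaces and deduce
Theorem~\ref{finite}. The sections needed there are constructed in Sect.~2.
Theorem~\ref{main} and Corollary~\ref{cy} are proved in Sect.~3.
Theorem~\ref{lift} is proved in Sect.~4, which uses only Lemma~\ref{model} from
the earlier sections.

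\section{A weak Lefschetz theorem for Berkovich spaces}

We use the following standard facts from [B1, Chapter 3]. The analytification of
a variety over $K$ is Hausdorff, locally compact and locally path connected. The
$K$-points of any nonempty Zariski open subset are dense in it. GAGA holds for
projective varieties. On a connected smooth analytic space, a section of a line
bundle which vanishes on a nonempty open set is zero; we call this the identity
theorem.

A topological covering of an analytic space is given the analytic structure for
which the projection is a local isomorphism.

\begin{thm}\label{lef}
Let $\Phi:U\to X$ be a morphism of smooth varieties over $K$, with $X$
projective, and let $Y\subset U$ be a smooth projective subvariety with conormal
bundle $N^*$. Assume that
\begin{enumerate}
\item[(i)] $\Phi$ is smooth at some point, and
\item[(ii)] for every line bundle $L$ on $X$, the sum
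\[
b(L)=\sum_{j\ge0}\dim H^0(Y,S^jN^*\otimes\Phi^*L)
\]
is finite.
\end{enumerate}
Then the image $G$ of $\pi_1(Y^\an)\to\pi_1(X^\an)$ has finite index.
\end{thm}

\begin{proof}
The count is that of [NR, Theorem 1.1]. Let $\pi:X_1\to X^\an$ be the connected
covering corresponding to $G$. Its degree $d\le\infty$ is the index of $G$. By
Proposition~\ref{sections} below, there is a line bundle $L$ on $X$ with
\[
d\le\dim H^0(X_1,\pi^*L).
\]

By the choice of $G$, the pullback of this covering to $U^\an$ has a section over
$Y^\an$. A section of a sheaf over a compact subset of a locally compact
Hausdorff space extends to a neighborhood. Hence there are a connected open
neighborhood $V$ of $Y^\an$ in $U^\an$ and a continuous lifting
$\Phi_1:V\to X_1$ of $\Phi$. It is analytic because $\pi$ is a local
isomorphism.

The map $\Phi_1^*:H^0(X_1,\pi^*L)\to H^0(V,\Phi^*L)$ is injective. Indeed, $V$
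contains a $K$-point $u$ at which $\Phi$ is smooth, and there $\Phi_1$ induces
an injection of local rings. If $\Phi_1^*s=0$, then $s$ vanishes near
$\Phi_1(u)$, so $s=0$ by the identity theorem.

Now filter $H^0(V,\Phi^*L)$ by the order of vanishing along $Y^\an$. The
filtration is separated, by Krull's intersection theorem and the identity
theorem. Its $j$th graded piece embeds in $H^0(Y^\an,S^jN^*\otimes\Phi^*L)$,
which is the corresponding space of algebraic sections by GAGA. Therefore
$d\le\dim H^0(V,\Phi^*L)\le b(L)<\infty$.
\end{proof}

\begin{rem}
The case $Y=U$, in which $N^*=0$, is allowed. It shows that a generically smooth
morphism of smooth projective varieties induces a homomorphism of fundamental
groups whose image has finite index.
\end{rem}

\begin{proof}[Proof of Theorem \ref{finite}]
Fix $x\in X(K)$ and put $\Gamma=\pi_1(X^\an,x)$. We apply Theorem~\ref{lef} to
the identity map of $X\times X$ and to the diagonal $\Delta$. The conormal
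bundle of $\Delta\cong X$ is $\Omega_X$. Every line bundle on $X$ is a subsheaf
of some $H^j$, so (ii) holds. Thus the image of $\pi_1(\Delta^\an)$ in
$\pi_1((X\times X)^\an,(x,x))$ has finite index.

The two projections define a homomorphism
\[
\pi_1((X\times X)^\an,(x,x))\longrightarrow\Gamma\times\Gamma .
\]
It is surjective, since loops in $(X\times\{x\})^\an$ and $(\{x\}\times X)^\an$
give the two factors. It carries the image of $\pi_1(\Delta^\an)$ onto the
diagonal subgroup. That subgroup therefore has finite index in
$\Gamma\times\Gamma$, and this index is the order of $\Gamma$.
\end{proof}

A finite topological covering of $X^\an$ is a finite \'etale morphism of analytic
spaces, and so is algebraic by GAGA. Hence:

\begin{cor}\label{simply}
If $\Omega_X$ is not pseudoeffective and $X$ has no nontrivial finite \'etale
cover, then $X^\an$ is simply connected.
\end{cor}

\section{Sections of line bundles on coverings}

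This section supplies the lower bound used in the proof of Theorem~\ref{lef}.
Let $O$ be the valuation ring of $K$, let $k$ be its residue field, and let $X$
be a smooth projective variety over $K$.

A \emph{model} of $X$ is a flat projective $O$-scheme $\fX$ with generic fiber
$X$. It is of finite presentation [RG, I.3.4.7]. There is a reduction map
$\red:X^\an\to\fX_k$, which maps $X(K)$ onto $\fX_k(k)$. The preimage of an open
set $U\subset\fX_k$ is a compact analytic domain, namely the generic fiber of the
formal completion of $\fX$ along $U$. It is affinoid if $U$ is affine.

By a \emph{cocycle} on a scheme $Z$ with values in a group $\Gamma$ we mean a
finite affine open cover $\{U_i\}$ of $Z$, together with locally constant
functions $g_{ij}:U_i\cap U_j\to\Gamma$ such that $g_{ij}g_{jl}=g_{il}$ on triple
intersections.

\begin{lem}\label{model}
Let $\Gamma=\pi_1(X^\an)$ and let $H$ be an ample line bundle on $X$. There exist
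a model $\fX$, an ample line bundle $M$ on $\fX$ extending a positive power of
$H$, and a $\Gamma$-valued cocycle $(U_i,g_{ij})$ on $\fX_k$ with the following
property. The universal covering of $X^\an$ is obtained by gluing the spaces
$V_i\times\Gamma$, where $V_i=\red^{-1}(U_i)$, by means of the functions
$g_{ij}\circ\red$.
\end{lem}

\begin{proof}
Every point of $X^\an$ has a strictly affinoid neighborhood contained in an
evenly covered open set. Cover $X^\an$ by finitely many such neighborhoods $W_a$,
and trivialize the universal covering over each. The transition functions are
constant on the connected components of the affinoid domains $W_a\cap W_b$.
These components are strictly affinoid and finite in number.

Embed $X$ in $\PP^N_K$ by a power of $H$ and take its closure in $\PP^N_O$. By
Raynaud's theory of formal models [BL, Sect.~4], after an admissible formal
blow-up each $W_a$, and each component of each $W_a\cap W_b$, is the generic
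fiber of an open formal subscheme. The center is a finitely generated ideal
containing a nonzero element of $O$, so the blow-up is algebraic. It is a model
$\fX$, and a large multiple of the hyperplane class minus the exceptional divisor
gives the bundle $M$.

Since every closed point of $\fX_k$ is the reduction of a point of $X(K)$, the
resulting open subsets of $\fX_k$ satisfy the same relations of inclusion,
covering and disjointness as their preimages. The transition functions therefore
descend to locally constant functions on the intersections of these open sets,
and the cocycle relation persists. It remains to pass to a finite affine
refinement.
\end{proof}

Suppose given a $\Gamma$-valued cocycle on a scheme $Z$, a $\Gamma$-set $\Sigma$,
and a quasi-coherent sheaf $\cF$ on $Z$. We write $\cF[\Sigma]$ for the
quasi-coherent sheaf obtained by gluing the direct sums
$\bigoplus_{t\in\Sigma}\cF|_{U_i}\,e_t$, with $g_{ij}$ permuting the summands.
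The functor $\cF\mapsto\cF[\Sigma]$ is exact and commutes with pullback.

\begin{lem}\label{serre}
Let $Z$ be a nonempty projective scheme over a noetherian ring, let $M$ be an
ample line bundle on $Z$, and let $(U_i,g_{ij})$ be a $\Gamma$-valued cocycle
with $U_1\ne\emptyset$. For all sufficiently large $m$, the following hold
simultaneously for every $\Gamma$-set $\Sigma$.
\begin{enumerate}
\item[(a)] $H^q(Z,M^m[\Sigma])=0$ for $q>0$.
\item[(b)] There is a section $\sigma\in H^0(Z,M^m)$ which generates $M^m$ at
some point of $U_1$, and for each $t\in\Sigma$ there is a section
$\sigma_t\in H^0(Z,M^m[\Sigma])$ equal to $\sigma e_t$ on $U_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T\subset Z$ be an irreducible closed subset with generic point $\eta$. Each
nonempty set $U_i\cap U_j\cap T$ is connected and contains $\eta$, so $g_{ij}$
has the constant value $g_{ij}(\eta)$ on it. If $\eta\in U_l$, this value is
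$g_{il}(\eta)g_{jl}(\eta)^{-1}$. The cocycle is thus trivial on $T$, and
\begin{equation}\label{split}
\cF[\Sigma]\cong\bigoplus_{t\in\Sigma}\cF
\qquad\text{if } \operatorname{Supp}\cF\subset T,
\end{equation}
by an isomorphism which is the given one on $U_l$.

The sheaf $\cO_Z$ has a finite filtration by coherent subsheaves whose successive
quotients $\cF_1,\dots,\cF_r$ have irreducible support. By Serre's theorem,
$H^q(Z,\cF_a\otimes M^m)=0$ for all $a$, all $q>0$, and all large $m$. Cohomology
on a noetherian space commutes with direct sums, so by \eqref{split} the same
vanishing holds for $(\cF_a\otimes M^m)[\Sigma]$, whatever $\Sigma$ may be. This
gives (a).

For (b), let $T$ be an irreducible component of $Z$ which meets $U_1$, and let
$\cF\subset\cO_Z$ be the coherent subsheaf of sections supported in $T$. It
coincides with $\cO_Z$ near the generic point $\eta$ of $T$. For large $m$ the
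sheaf $\cF\otimes M^m$ is globally generated, so it has a section $\sigma$ which
generates $M^m$ at $\eta$. Placing $\sigma$ in the summand of \eqref{split}
indexed by $t$, with $l=1$, gives $\sigma_t$.
\end{proof}

\begin{prop}\label{sections}
There is a line bundle $L$ on $X$ such that every connected topological covering
$\pi:X_1\to X^\an$, of degree $d\le\infty$, satisfies
\[
d\le\dim H^0(X_1,\pi^*L).
\]
\end{prop}

\begin{proof}
Take $\fX$, $M$ and $(U_i,g_{ij})$ from Lemma~\ref{model}, with
$U_1\ne\emptyset$. The space $X_1$ is glued from the spaces $V_i\times\Sigma$,
where $\Sigma$ is a $\Gamma$-set with $d$ elements. Fix $\varpi\in O$ with
$0<|\varpi|<1$, and put $R=O/\varpi$ and $\fX_\nu=\fX\otimes O/\varpi^\nu$. Each
$\fX_\nu$ has the same underlying space as $\fX_k$ and carries the same cocycle.

The ring $R$ is not noetherian, but its maximal ideal $\mathfrak m$ consists of
nilpotent elements. If $A\subset R$ is a finitely generated subring, its
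localization at $A\cap\mathfrak m$ is therefore an artinian local subring of $R$,
and $R$ is the filtered union of these. By [EGA, IV, Sect.~8 and 11.2.6], there
are such a subring $R_0$ and a flat projective $R_0$-scheme $Z$ with
$\fX_1=Z\otimes_{R_0}R$. We may arrange that $M$ comes from an ample line bundle
$M_0$ on $Z$, that the $U_i$ come from affine open subsets of $Z$, and that the
finitely many nonempty level sets of the $g_{ij}$ come from open subsets of $Z$.
As $\fX_1\to Z$ is surjective, these data form a cocycle on $Z$.

Fix $m$ as in Lemma~\ref{serre} for $(Z,M_0)$, and let $L=M^m|_X$. This choice
does not depend on $\Sigma$. Write $\cE_\nu$ for the sheaf $M^m[\Sigma]$ on
$\fX_\nu$.

The alternating \v Cech complex of $M_0^m[\Sigma]$ is a bounded complex of flat
$R_0$-modules, and it is exact in positive degrees by Lemma~\ref{serre}(a). It
remains so after tensoring with $R$. Hence $H^1(\fX_1,\cE_1)=0$. By the flatness
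of $\fX$, there are exact sequences
\[
0\longrightarrow\cE_1\xrightarrow{\ \varpi^\nu\ }\cE_{\nu+1}
\longrightarrow\cE_\nu\longrightarrow0 .
\]
So every global section of $\cE_1$ lifts to a compatible system of global
sections of the $\cE_\nu$.

Over $U_i$, each component of such a system is an element of
$\varprojlim H^0(U_i,M^m/\varpi^\nu)$, and so defines an analytic section of $L$
on $V_i$. We get a section of $\pi^*L$ on each domain $V_i\times\{t\}$, and these
sections agree on overlaps by the definition of $\cE_\nu$. Every point of $X_1$
has a neighborhood covered by finitely many of the domains. The sections
therefore glue to an element of $H^0(X_1,\pi^*L)$.

Apply this to the pullbacks to $\fX_1$ of the sections $\sigma_t$ of
Lemma~\ref{serre}(b), and call the results $s_t$. Choose $x\in X(K)$ whose
reduction lies in the nonempty open subset of $U_1$ on which $\sigma$ generates
$M^m$. Regard $x$ as an $O$-point of $\fX$, and choose a generator of $x^*M^m$.
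In terms of this generator, the values of $s_t$ on the fiber
$\pi^{-1}(x)=\{x\}\times\Sigma$ lie in $O$ and satisfy
\[
s_t(x,t')\equiv u\,\delta_{tt'}\pmod\varpi
\]
for a unit $u$. Every finite principal submatrix of $(s_t(x,t'))$ is thus
invertible, and the $d$ sections $s_t$ are linearly independent.
\end{proof}

\section{Varieties with trivial or nef anticanonical class}

In this section all fields have characteristic zero. We call a smooth projective
variety over an algebraically closed field \emph{elementary} if it has no
nontrivial finite \'etale cover and its cotangent bundle is not pseudoeffective.
Both conditions are invariant under extension of algebraically closed fields. By
Corollary~\ref{simply}, an elementary variety over $K$ has a simply connected
analytification.

A smooth projective rationally connected variety $F$ is elementary. It is simply
connected, and a dense open subset is covered by very free rational curves of
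some fixed $H$-degree $c$ [D, Chapter 4]. On such a curve,
$S^i\Omega_F\otimes H^j$ has no nonzero section when $i>cj$. Further examples
come from the following algebraic version of the count in Sect.~1 (compare
Hironaka and Matsumura [HM]).

\begin{lem}\label{etale}
If $Y$ is a smooth projective variety and $\Omega_Y$ is not pseudoeffective, then
some connected finite \'etale cover of $Y$ is elementary.
\end{lem}

\begin{proof}
Choose an ample line bundle $B$ on $Y\times Y$ such that
$L=\omega_{Y\times Y}\otimes B$ has a nonzero section. Let $Y'\to Y$ be a
connected Galois \'etale cover with finite group $G$. The quotient
$Z=(Y'\times Y')/G$ by the diagonal action is a connected \'etale cover of
$Y\times Y$ of degree $|G|$, and the diagonal $\Delta$ lifts to it. By Kodaira
vanishing and the multiplicativity of the Euler characteristic,
$h^0(Z,L)=|G|\,h^0(Y\times Y,L)$. Filtering by the order of vanishing along the
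lifted diagonal, we find
\[
|G|\le h^0(Z,L)\le\sum_{j\ge0}h^0(Y,S^j\Omega_Y\otimes L|_\Delta)<\infty .
\]
The bound is independent of $G$, so the \'etale fundamental group of $Y$ is
finite. Let $Y'$ now be the universal \'etale cover, of degree $e$. The product
of the conjugates of a nonzero section of $S^i\Omega_{Y'}\otimes H^j$ is a
nonzero section of $S^{ei}\Omega_Y\otimes H^{ej}$. Hence $\Omega_{Y'}$ is not
pseudoeffective.
\end{proof}

We quote three results from complex geometry. In (a) and (b), Calabi--Yau and
irreducible symplectic varieties are allowed canonical singularities, as in [HP].

\begin{thm}\label{structure}
The following hold over $\C$.
\begin{enumerate}
\item[(a)] {\rm (Beauville [Be] in the smooth case; [HP, Theorem 1.5].)}
A projective klt variety with numerically trivial canonical class has a finite
cover, \'etale in codimension one, which is a product of an abelian variety,
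Calabi--Yau varieties and irreducible symplectic varieties.
\item[(b)] {\rm ([HP, Theorem 1.6] for varieties smooth in codimension two; [G].)}
If $Y$ is Calabi--Yau or irreducible symplectic and $H$ is ample on $Y$, there is
a $c>0$ such that $H^0(Y_{\rm reg},S^i\Omega\otimes H^j)=0$ for $j\ge1$ and
$i>cj$.
\item[(c)] {\rm ([CH], [MW].)}
A projective manifold with nef anticanonical class has a finite \'etale cover of
the form $(\widetilde B\times F)/\pi_1(B)$. Here $B$ is a projective manifold
with numerically trivial canonical class and universal cover $\widetilde B$, the
manifold $F$ is rationally connected, and $\pi_1(B)$ acts on $F$ through a
homomorphism $\rho:\pi_1(B)\to\Aut(F)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{tower}
Let $X$ be as in Theorem~\ref{main}. There are smooth morphisms of smooth
projective varieties over $K$,
\[
Z=Z_r\to Z_{r-1}\to\dots\to Z_0=A,
\]
each having a section and elementary geometric fibers, such that $A$ is an
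abelian variety of dimension at most $n$ and there is a dominant rational map
$Z\dashrightarrow X$.
\end{lem}

\begin{proof}
We first prove the statement over $\C$. Let $Y$ be as in
Theorem~\ref{structure}(b), and let $\mu:\widehat Y\to Y$ be a projective
resolution which is an isomorphism over $Y_{\rm reg}$. Since $\mu^*H$ is big, an
ample line bundle on $\widehat Y$ embeds in a power of $\mu^*H$. Restricting
sections to $Y_{\rm reg}$, we see that $\Omega_{\widehat Y}$ is not
pseudoeffective. By Lemma~\ref{etale}, $\widehat Y$ has an elementary finite
\'etale cover. In case (i), Theorem~\ref{structure}(a) now shows that $X$ is
dominated by an $n$-dimensional product $A\times Y_1\times\dots\times Y_r$ with
the $Y_i$ elementary. The successive projections form the required tower.

In case (ii), take the cover given by Theorem~\ref{structure}(c). After a finite
\'etale base change, the preceding paragraph allows us to assume that
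$B=A\times Y_1\times\dots\times Y_{r-1}$, with the $Y_i$ elementary and simply
connected [Be]. Then $\pi_1(B)=\pi_1(A)$ is abelian. Its image under $\rho$ fixes
the class of an ample line bundle restricted from the total space. Since
$H^1(F,\cO_F)=0$, the stabilizer of this class in $\Aut(F)$ is a linear algebraic
group. After an isogeny of $A$, the Zariski closure of the image of $\rho$ is
connected and abelian, so it has a fixed point in $F$ by Borel's theorem. This
point gives a section of $(\widetilde B\times F)/\pi_1(B)\to B$. The geometric
fibers of this smooth morphism are rationally connected, and hence elementary.
We take it as the top step of the tower.

Finally, the variety $X$ over $K$, together with the birational map in case (i),
is defined over a countable algebraically closed subfield $k_0\subset K$. Embed
$k_0$ in $\C$. The data constructed above are defined over a countable
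algebraically closed field $k_1$ with $k_0\subset k_1\subset\C$. As $K$ is
uncountable and algebraically closed, $k_1$ embeds in $K$ over $k_0$, and base
change gives the lemma.
\end{proof}

The next lemma controls the fundamental group along such a tower. Closely related
K\"unneth and birational invariance theorems for the tempered fundamental group
were proved by Lepage [L].

\begin{lem}\label{descent}
Let $f:Z\to B$ be a morphism of smooth projective varieties over $K$. Assume that
$f$ is either a smooth morphism with a section and with elementary geometric
fibers, or the blow-up of a smooth subvariety. Then
$f_*:\pi_1(Z^\an)\to\pi_1(B^\an)$ is injective.
\end{lem}

\begin{proof}
Let $\widetilde Z\to Z^\an$ be the universal covering, with group $\Gamma$. Fix
$b\in B^\an$, with completed residue field $\mathcal H(b)$, and let $K_b$ be the
completion of an algebraic closure of $\mathcal H(b)$. The fiber $F$ of
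$Z^\an\to B^\an$ over $b$ is the analytification of
$Z_b=Z\times_B\Spec\mathcal H(b)$. It is the topological quotient of
$\overline F=(Z_b\otimes K_b)^\an$ by the absolute Galois group of
$\mathcal H(b)$ [B1, Sect.~1.3].

In both cases $Z_b$ has an $\mathcal H(b)$-rational point, and $Z_b\otimes K_b$
is elementary; for a blow-up, $Z_b$ is a point or a projective space. Thus
$\overline F$ contains a Galois fixed point, and it is simply connected by
Corollary~\ref{simply} applied over $K_b$. The map $\overline F\to Z^\an$
therefore has a lifting $\lambda:\overline F\to\widetilde Z$. For each Galois
automorphism $\tau$, the lifting $\lambda\circ\tau$ agrees with $\lambda$ at the
fixed point, and hence everywhere. So $\lambda$ descends to a section of
$\widetilde Z$ over the compact connected set $F$.

This section extends to a neighborhood of $F$. By compactness, the neighborhood
contains $f^{-1}(W_b)$ for some open neighborhood $W_b$ of $b$. Two of the
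sections so obtained differ by a locally constant function
$f^{-1}(W_b\cap W_{b'})\to\Gamma$. Since $Z^\an\to B^\an$ is a closed surjection
with connected fibers, this function comes from a locally constant function on
$W_b\cap W_{b'}$. Hence $\widetilde Z$ is the pullback of a principal
$\Gamma$-covering of $B^\an$, and the identity map of $\Gamma$ factors through
$f_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $Z$ and $A$ from Lemma~\ref{tower}. By Hironaka's theorem, there is a
composition $Z'\to Z$ of blow-ups with smooth centers such that the induced map
$Z'\to X$ is a morphism. By Lemma~\ref{descent}, $\pi_1(Z'^{\,\an})$ embeds in
$\pi_1(A^\an)$. The latter group is free abelian of rank at most $\dim A\le n$,
by the uniformization of abelian varieties [B1, Sect.~6.5]. The morphism
$Z'\to X$ is surjective, and so generically smooth. By the remark following
Theorem~\ref{lef}, the image of $\pi_1(Z'^{\,\an})$ in $\pi_1(X^\an)$ has finite
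index. This proves the first assertion.

A finitely generated virtually abelian group is residually finite. If $X$ has no
nontrivial finite \'etale cover, then $\pi_1(X^\an)$ has no nontrivial finite
quotient, and it is therefore trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cy}]
The first assertion is a case of Theorem~\ref{main}. Suppose that $X$ is defined
over a finite extension of $\Q_p$. By a theorem of Berkovich [B3], the cohomology
$H^i(X^\an,\Q_p)$ of the topological space embeds in
$H^i_{\text{\'et}}(X,\Q_p)$, and its image is fixed by an open subgroup of the
inertia group. The image thus has Hodge--Tate weight zero. In the Hodge--Tate
decomposition [F], the weight zero occurs with multiplicity $h^i(X,\cO_X)$. Hence
\[
\dim H^i(X^\an,\Q)\le h^i(X,\cO_X)\qquad\text{for all } i .
\]
For a strict Calabi--Yau variety, $X^\an$ is therefore a simply connected space
with the rational cohomology of a point or of $S^n$. The rational Hurewicz
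theorem gives the conclusion.
\end{proof}

\section{Positive characteristic}

We now prove Theorem~\ref{lift}. The idea is to realize the special fiber of a
suitable model of $X$ as the special fiber of a model of the lift. We need two
facts about reduced special fibers, both from [BLR]; here $K$ may have any
characteristic.

\begin{thm}[Bosch--L\"utkebohmert--Raynaud]\label{reduced}
Let $\fX$ be a model of a smooth projective variety $X$ over $K$.
\begin{enumerate}
\item[(a)] There is a finite morphism $\fX^+\to\fX$ of models of $X$ such that
$\fX^+_k$ is reduced.
\item[(b)] If $\fX_k$ is reduced and $U\subset\fX_k$ is an affine open set, then
every power-bounded analytic function on $\red^{-1}(U)$ is a formal function on
$U$.
\end{enumerate}
\end{thm}

No extension of the ground field is needed in (a), because $K$ is algebraically
closed. Applying (b) to idempotents shows that, when $\fX_k$ is reduced, every
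locally constant function on $\red^{-1}(U)$ is the pullback of a locally constant
function on $U$.

\begin{proof}[Proof of Theorem \ref{lift}]
Let $f:\mathcal X\to S$ be the family defining the lift, let $\mathcal L$ be a
relatively ample line bundle, and put $\Gamma=\pi_1(X^\an)$. Apply
Lemma~\ref{model} with $H=\mathcal L|_X$, and pull the result back along the
finite morphism of Theorem~\ref{reduced}(a). We obtain a model $\fX$ with reduced
special fiber, a cocycle $(U_i,g_{ij})$ on $\fX_k$ which gives the universal
covering of $X^\an$, and an ample line bundle $M$ extending $\mathcal L^m|_X$ for
some $m>0$.

After replacing $M$ by a high power, we may assume that $M$ is very ample and
that $H^0(\fX,M)$ is free of finite rank $N+1$. We may also assume that
$\mathcal L^m$ is relatively very ample, and that $f_*\mathcal L^m$ is locally
free and commutes with base change. Let $P\to S$ be the bundle of frames of
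$f_*\mathcal L^m$. It is integral, and its function field $E$ has characteristic
zero. A frame embeds the corresponding fiber in $\PP^N$, so there is a morphism
from $P$ to the Hilbert scheme of $\PP^N_\Z$. Let $T$ be the closure of its
image, with the reduced structure.

A basis of $H^0(\fX,M)$ embeds $\fX$ in $\PP^N_O$ and so defines an $O$-point of
the Hilbert scheme. Its generic point lies in the image of $P$. Hence its closed
point maps to a point $\xi\in T$, with residue field $\kappa\subset k$ of
characteristic $p$. The noetherian local domain $\cO_{T,\xi}$ is not a field, and
$E$ is finitely generated over its fraction field. There is therefore a discrete
valuation ring with fraction field $E$ which dominates $\cO_{T,\xi}$
[EGA, II, 7.1.7]. Extend this valuation to a complete algebraically closed field
$K'\supset E$ whose residue field $k'$ is large enough to admit an embedding of
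$k$ over $\kappa$. Pulling back the universal family to the valuation ring of
$K'$, we get a model $\fX'$ of $X'=X_0\otimes K'$ with
\[
\fX'_{k'}\cong\fX_k\otimes_kk' .
\]
This special fiber is reduced, since $k$ is algebraically closed.

Put $V_i'=\red^{-1}(U_i\otimes k')\subset X'^{\,\an}$. These sets form a finite
closed cover, and the $g_{ij}$ pull back to locally constant functions on their
intersections. Gluing the spaces $V_i'\times\Gamma$ gives a principal
$\Gamma$-covering of $X'^{\,\an}$. Indeed, each point has a neighborhood which
meets only those $V_i'$ containing the point, and on which the transition
functions are constant wherever they are defined. Let $G\subset\Gamma$ be the
image of the monodromy homomorphism $\pi_1(X'^{\,\an})\to\Gamma$. We must show
that $G=\Gamma$.

The associated covering of $X'^{\,\an}$ with fiber $\Gamma/G$ has a section. In
other words, there are locally constant functions $c_i:V_i'\to\Gamma/G$ with
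$c_i=g_{ij}c_j$. By Theorem~\ref{reduced}(b), each $c_i$ comes from a locally
constant function on $U_i\otimes k'$. The connected components of $U_i$ are
geometrically connected, so it comes from one on $U_i$. The relations
$c_i=g_{ij}c_j$ hold on $U_i\cap U_j$, because every closed point of $\fX'_{k'}$
is a reduction. Pulling these functions back to $X^\an$, we obtain a section of
the connected covering of $X^\an$ with fiber $\Gamma/G$. Hence $G=\Gamma$.
\end{proof}

\begin{thebibliography}{KLSV}

\bibitem[A]{A} Y. Andr\'e, \emph{Period mappings and differential equations. From
$\C$ to $\C_p$}, MSJ Memoirs 12, Math. Soc. Japan, 2003.

\bibitem[Be]{Be} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la
premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem[B1]{B1} V. Berkovich, \emph{Spectral theory and analytic geometry over
non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

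\bibitem[B2]{B2} V. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally
contractible}, Invent. Math. 137 (1999).

\bibitem[B3]{B3} V. Berkovich, \emph{An analog of Tate's conjecture over local
and finitely generated fields}, Internat. Math. Res. Notices (2000), no.~13.

\bibitem[BL]{BL} S. Bosch and W. L\"utkebohmert, \emph{Formal and rigid
geometry~I. Rigid spaces}, Math. Ann. 295 (1993).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{Formal and
rigid geometry~IV. The reduced fibre theorem}, Invent. Math. 119 (1995).

\bibitem[CH]{CH} J. Cao and A. H\"oring, \emph{A decomposition theorem for
projective manifolds with nef anticanonical bundle}, J. Algebraic Geom. 28 (2019).

\bibitem[D]{D} O. Debarre, \emph{Higher-dimensional algebraic geometry},
Springer, 2001.

\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de
g\'eom\'etrie alg\'ebrique} II and IV$_3$, Publ. Math. IH\'ES 8 (1961) and 28
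(1966).

\bibitem[F]{F} G. Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. 1
(1988).

\bibitem[FH]{FH} W. Fulton and J. Hansen, \emph{A connectedness theorem for
projective varieties, with applications to intersections and singularities of
mappings}, Ann. of Math. 110 (1979).

\bibitem[G]{G} C. Gachet, \emph{Positivity of the cotangent sheaf of singular
Calabi--Yau varieties}, Math. Res. Lett. 29 (2022).

\bibitem[HM]{HM} H. Hironaka and H. Matsumura, \emph{Formal functions and formal
embeddings}, J. Math. Soc. Japan 20 (1968).

\bibitem[HP]{HP} A. H\"oring and T. Peternell, \emph{Algebraic integrability of
foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).

\bibitem[KLSV]{KLSV} J. Koll\'ar, R. Laza, G. Sacc\`a and C. Voisin,
\emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier
68 (2018).

\bibitem[KX]{KX} J. Koll\'ar and C. Xu, \emph{The dual complex of Calabi--Yau
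pairs}, Invent. Math. 205 (2016).

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Affine structures and
non-Archimedean analytic spaces}, in: The unity of mathematics, Progr. Math. 244,
Birkh\"auser, 2006.

\bibitem[L]{L} E. Lepage, \emph{Tempered fundamental group and metric graph of a
Mumford curve}, Publ. Res. Inst. Math. Sci. 46 (2010).

\bibitem[MW]{MW} S. Matsumura and J. Wang, \emph{Structure theorem for projective
klt pairs with nef anti-canonical divisor}, arXiv:2105.14308.

\bibitem[NR]{NR} T. Napier and M. Ramachandran, \emph{The $L^2$
$\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler
manifolds}, J. Amer. Math. Soc. 11 (1998).

\bibitem[Ni]{Ni} J. Nicaise, \emph{Berkovich skeleta and birational geometry},
arXiv:1409.5229.

\bibitem[NX]{NX} J. Nicaise and C. Xu, \emph{The essential skeleton of a
degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).

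\bibitem[No]{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann.
Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[RG]{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de
projectivit\'e}, Invent. Math. 13 (1971).

\end{thebibliography}

\end{document}
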